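\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\sC}{\mathcal C}
\newcommand{\sU}{\mathscr U}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\gF}{\mathfrak F}
\newcommand{\gN}{\mathfrak N}
\newcommand{\lt}{\mathrm{lt}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\sqrt{-1}\,}
\renewcommand{\O}{\mathrm O}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
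\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\title[Global Torelli for flat families]{A global Torelli theorem for flat families of symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a global Torelli theorem for primitive symplectic varieties in which the singularities are allowed to change. Consider a flat deformation class whose $\Q$-factorial terminal members have $b_2\geq5$ or quotient singularities. The pairs formed by a member and a K\"ahler class are then classified by all the points of an arithmetic quotient, and the locally trivial deformation classes are the strata of an arrangement in it. We also show that the period map is a homeomorphism for the Gromov--Hausdorff topology of the singular Ricci-flat metrics, and that at fixed volume these metrics collapse exactly when the periods diverge.
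\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Within its deformation class, an irreducible symplectic manifold is determined by the monodromy orbit of its period and a K\"ahler class. This is Verbitsky's global Torelli theorem \cite{Ver13}, in the form given by Markman \cite{Mar11}. Bakker and Lehn carried the theory over to singular varieties $X$ with $b_2(X)>4$. They first assumed an irreducible symplectic resolution \cite[Theorem 1.3]{BL21}, and later treated all primitive symplectic varieties \cite[Theorem 1.1]{BL22}, obtaining surjectivity of the period map in the $\Q$-factorial terminal case. Menet \cite{Men20} treated orbifolds.

These theorems concern locally trivial families, so they see one type of singularities at a time. For $K3$ surfaces one knows more. Surfaces with rational double points fill all the gaps in the image of the period map for pairs \cite{Mor83,KT87}, and they are the non-collapsed limits of the Ricci-flat metrics \cite{And92,OO21}. The purpose of this article is to establish the same picture in every dimension, for flat families with arbitrary symplectic singularities.

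Call two primitive symplectic varieties \emph{flat deformation equivalent} if they are joined by a chain of flat proper families over discs with primitive symplectic fibers. Fix an equivalence class $\gF$. Every $X\in\gF$ has a $\Q$-factorial terminalization $\pi:Y\to X$, and these $Y$ form a single locally trivial deformation class (Corollary \ref{cor class}). Let $(\Lambda,q)$ be their Beauville--Bogomolov--Fujiki lattice and $\Omega$ its period domain. Let $\gN$ be a connected component of their marked moduli space, and let $\Gamma\subset\O(\Lambda)$ be the stabilizer of $\gN$, that is, the monodromy group. Denote by $\sC$ the connected component of
\[
\{(p,\omega)\in\Omega\times\Lambda_\R\mid \omega\perp p,\ q(\omega)>0\}
\]
that contains the K\"ahler classes of the members of $\gN$. If $\omega$ is a K\"ahler class on $X$ and $(Y,\mu)\in\gN$, we call
\[
x=(\mu\pi^*H^{2,0}(X),\ \mu\pi^*\omega)\in\sC
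\]
a \emph{period} of $(X,\omega)$. We assume that
\begin{equation}\tag{$*$}\label{star}
\operatorname{rk}\Lambda\geq5,\quad\text{or $Y$ has at worst quotient singularities.}
\end{equation}
This puts no condition on $b_2(X)$. It always holds if $X$ has a symplectic resolution.

\begin{theorem}\label{thm flat}
Assume \eqref{star}.
\begin{enumerate}
\item Taking periods is a bijection from the set of isomorphism classes of pairs $(X,\omega)$, with $X\in\gF$ and $\omega$ a K\"ahler class, onto $\Gamma\backslash\sC$.
\item There is a $\Gamma$-invariant set $\Delta\subset\Lambda$ of negative vectors, with $\{x\in\sC\mid x\perp\delta\}_{\delta\in\Delta}$ locally finite, such that the following holds. If $x$ is a period of $(X,\omega)$, the orthogonal complement of $\mu\pi^*H^2(X,\Q)$ in $\Lambda_\Q$ is the span $N(x)$ of $\Delta\cap x^\perp$.
\item The assignment $X\mapsto N(x)$ identifies the locally trivial deformation classes in $\gF$ with the $\Gamma$-orbits of negative definite subspaces of $\Lambda_\Q$ spanned by subsets of $\Delta$. The class of $N'$ occurs among the arbitrarily small flat deformations of $X$ if and only if $\gamma N'\subset N(x)$ for some $\gamma\in\Gamma$.
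\end{enumerate}
\end{theorem}

Restricting to one stratum gives back the theorem of Bakker and Lehn, with neither a resolution nor a bound on $b_2(X)$. It also determines the K\"ahler cones and the locally trivial monodromy group; see Corollary \ref{cor lt}.

The second theorem identifies the topology of $\Gamma\backslash\sC$ geometrically. A pair $(X,\omega)$ has a singular Ricci-flat metric, which makes $X$ a compact metric space. We write $(X_i,\omega_i)\to(X,\omega)$ if there are Gromov--Hausdorff approximations $X\to X_i$ with errors tending to zero which, on each compact subset of $X^\reg$, are eventually smooth embeddings into $X_i^\reg$ along which the metrics and complex structures converge smoothly.

\begin{theorem}\label{thm metric}
Assume \eqref{star}.
\begin{enumerate}
\item Pairs in $\gF$ satisfy $(X_i,\omega_i)\to(X,\omega)$ if and only if their periods converge in $\Gamma\backslash\sC$ to the period of $(X,\omega)$.
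\item For each $D>0$, the periods of the pairs with diameter at most $D$ and volume at least $1/D$ form a compact subset of $\Gamma\backslash\sC$.
\end{enumerate}
In particular, every compact non-collapsed limit of members of $\gF$ is a member of $\gF$.
\end{theorem}

In higher dimensions the closest earlier results are the following. Amerik and Verbitsky \cite{AV15} determined the periods of smooth hyperk\"ahler structures, and $\Delta$ plays the role of their MBM classes. Odaka and Oshima \cite[\S8]{OO21} showed that the locally symmetric variety attached to a moduli space of \emph{polarized manifolds} parametrizes polarized symplectic varieties with continuously varying metrics; see also \cite{KLSV18}. Namikawa \cite{Nam06} described the flat deformations of projective symplectic varieties locally, and Lehn, Mongardi and Pacienza \cite{LMP24} studied walls and reflections in the projective terminal case. The theorems above require neither a polarization nor a smoothing.

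We rely on two recent preprints: the transcendental basepoint-free theorem of Hacon and Xie \cite{HX26} and, for Theorem \ref{thm metric} only, the RCD theorem of Guo, Song and Sturm \cite{GSS26}. We do not remove \eqref{star}. It enters only through the known Torelli theorem for $Y$ (Theorem \ref{thm T}), and the proofs apply to any class for which the conclusion of that theorem holds.

\subsection*{Outline}
In Section \ref{sec term} we transport the birational geometry of contractions from projective to K\"ahler varieties. In Section \ref{sec flat} we show that all flat deformations come from a terminalization. Section \ref{sec period} contains the proof of Theorem \ref{thm flat}. In Section \ref{sec metric} we prove that the metric depends continuously on the period. In Section \ref{sec collapse} we show, by an eigenvalue estimate for line bundles with small curvature, that a non-collapsed metric admits no short integral class. This yields Theorem \ref{thm metric}.

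\subsection*{Notation and Conventions}
Varieties are complex analytic, of complex dimension $m=2n$ and real dimension $d=4n$. Integral cohomology is taken modulo torsion. A variety is $\Q$-factorial if every reflexive sheaf of rank one has an invertible reflexive power. Nef classes are limits of K\"ahler classes. Parallel transport always refers to locally trivial families. A smooth function on a singular space is locally the restriction of a smooth function on an ambient manifold.

\section{Symplectic varieties and their terminalizations}\label{sec term}

A \emph{primitive symplectic variety} is a normal compact K\"ahler variety $X$ with rational singularities such that $H^1(X,\sO_X)=0$ and $H^0(X^\reg,\Omega^2)$ is spanned by a symplectic form $\sigma$. By a \emph{contraction} we mean a bimeromorphic morphism $Y\to X$ of such varieties. It is a \emph{terminalization} if $Y$ is $\Q$-factorial and terminal. We begin with the results that we quote.

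\begin{theorem}[{\cite[\S\S4--6]{BL22}, \cite{AV21}}]\label{thm basic}
Let $X$ be primitive symplectic.
\begin{enumerate}
\item $H^2(X,\Z)$ carries a pure Hodge structure and a form $q$ of signature $(3,b_2-3)$, which satisfies the Fujiki relation $\int_X\alpha^{2n}=c\,q(\alpha)^n$ with $c>0$.
\item The universal locally trivial deformation is topologically trivial and has primitive symplectic fibers. The period map identifies its base $\Def^\lt(X)$ with an open subset of the period domain. Projective fibers are dense in every curve in the base. If one fiber is $\Q$-factorial and terminal, all are.
\item For a contraction $\pi:Y\to X$ there is an orthogonal decomposition $H^2(Y,\Q)=\pi^*H^2(X,\Q)\oplus N(Y/X)$. The space $N(Y/X)$ is negative definite and is spanned by the $q$-duals of the contracted curves.
\end{enumerate}
\end{theorem}

A class in $N(Y/X)$ close to the projection of a K\"ahler class is relatively ample. So a contraction is projective, it is determined by the curves it contracts, and it is an isomorphism if and only if $N(Y/X)=0$.

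\begin{theorem}\label{thm proj}
Let $Y\to X$ be a terminalization with $X$ projective.
\begin{enumerate}
\item \textup{\cite[Main Theorem, Theorem 1]{Nam06}} Every small flat deformation of $Y$ is locally trivial, and the Kuranishi space $\Def(X)$ is smooth of dimension $b_2(Y)-2$.
\item \textup{\cite[\S\S3--4]{LMP24}} The reflection in a prime divisor $E\subset Y$ with $q(E)<0$ is a monodromy operator. A birational map from $Y$ to another projective $\Q$-factorial terminal primitive symplectic variety induces a parallel transport operator.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{HX26}}]\label{thm bpf}
A nef class $\omega$ with $q(\omega)>0$ on a primitive symplectic variety $Y$ is the pullback of a K\"ahler class under a contraction $Y\to X$.
\end{theorem}

This is the cited theorem for the generalized klt pair with zero boundary and nef part $\omega$. The class $\omega$ is big because $\int\omega^m>0$. Hence the morphism is bimeromorphic, and its normal K\"ahler target is primitive symplectic.

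\begin{theorem}[\cite{Ver13}, {\cite[Theorem 1.1]{Men20}, \cite[Theorem 1.1]{BL22}}]\label{thm T}
Under \eqref{star}, the period map $\gN\to\Omega$ is surjective, and any two points of a fiber are inseparable.
\end{theorem}

Contractions deform along small locally trivial deformations by \cite[\S2]{BGL22}. We need a version in which the neighborhood does not depend on the contraction.

\begin{lemma}\label{lem transport}
Let $\sX\to\Def^\lt(X)$ be the universal family. There is a ball $B\ni0$ such that, for every $t\in B$, every contraction $\pi:Y\to X_t$ extends to a family of contractions $\sY\to\sX_B$ which, locally on $\sX_B$, is a product with $B$.
\end{lemma}

\begin{proof}
The symplectic forms identify vector fields with reflexive $1$-forms, so the extension theorem of \cite{KS21} gives $\pi_*T_Y=T_{X_t}$. Thus local vector fields on $X_t$, possibly with holomorphic parameters, lift to $Y$. By properness so do their flows.

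Choose finitely many trivializations $\sU_a\cong U_a\times B$ and open sets $U_a'\Subset U_a$. For small $B$ we can arrange that the sets $\sU'_a=U_a'\times B$ cover $\sX_B$, and that each section $\{u\}\times B\subset\sU_a'$ meeting $\sU_b'$ lies in $\sU_b$. These choices do not involve $t$ or $\pi$.

Let $\sY_a\to\sU_a$ be the product of $\pi^{-1}(U_a\times\{t\})$ with $B$. The horizontal vector fields of two trivializations differ by vertical ones, so those of $\sU_a$ lift to $\sY_b$. Flowing along them from the fiber over $t$ identifies $\sY_a$ with $\sY_b$ over $\sU_a'\cap\sU_b'$. Isomorphisms of modifications are unique, so the $\sY_a$ glue.

Each $Y_s\to X_s$ is crepant, and it remains to see that $Y_s$ is K\"ahler. Let $\nu\in N(Y/X_t)$ be integral and relatively ample. The Fujiki relation gives $\int\nu\alpha^{m-1}=0$ for all $\alpha\in H^2(X_t,\C)$. Hence $\int_{Y_s}\nu\,\sigma_s^n\bar\sigma_s^{n-1}=0$, so $\nu$ vanishes in $H^2(Y_s,\sO)=\C\bar\sigma_s$ and is the class of a line bundle. This bundle is relatively ample, because the fibers of the contraction and the restrictions of $\nu$ to them do not change with $s$.
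\end{proof}

\begin{proposition}\label{prop fan}
Let $X$ be primitive symplectic.
\begin{enumerate}
\item $X$ has a terminalization $Y\to X$. Any two are related by a parallel transport operator which is the identity on $H^2(X,\Z)$.
\item The relative nef cone of $Y\to X$ is a rational polyhedral cone in $N_\R$, where $N=N(Y/X)$. Each of its rational classes is the pullback of a relatively ample class on an intermediate contraction $Y\to X'\to X$. The spaces $N(Y/X')$ of dimension one span $N$.
\item There are finitely many terminalizations $Y_j\to X$, with parallel transport operators $H^2(Y_j,\Z)\to H^2(Y,\Z)$ which are the identity on $H^2(X,\Z)$, such that the images $\tau_j$ of their relative nef cones cover $N_\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
The ball of Lemma \ref{lem transport} contains a projective fiber. The lemma transports contractions between this fiber and $X$ in both directions, and the construction preserves morphisms between them and the classes of contracted curves. We may therefore assume that $X$ is projective. Then (1) follows from \cite[Corollary 1.4.3]{BCHM10} and Theorem \ref{thm proj}(2), and (2) follows from the relative cone and basepoint-free theorems.

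For (3), the exceptional prime divisors $E$ lie in $N$ by the Fujiki relation. Their reflections generate a finite group of monodromy operators fixing $H^2(X,\Z)$. In each orbit of this group in $N$, an element $\nu$ with minimal pairing against a fixed ample class satisfies $q(\nu,E)\geq0$ for all $E$.

Run a $\nu$-minimal model program with scaling over $X$. It terminates, and only finitely many models occur as $\nu$ varies \cite[Corollaries 1.1.5 and 1.4.2]{BCHM10}. Its flops are parallel transport operators, so they preserve the inequalities $q(\nu,E)\geq0$. No step contracts a divisor $E$: the dual of a contracted curve would be a positive multiple of $E$, and $\nu$ would be nonnegative on that curve. So $\nu$ becomes relatively nef on a terminalization. The resulting finitely many closed cones and their translates under the reflection group cover $N$, and hence $N_\R$.
\end{proof}

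\section{Flat deformations}\label{sec flat}

Let $f:\sX\to S$ be a flat deformation of a primitive symplectic variety $X$ over a germ, possibly nonreduced. We have $H^1(X,\sO_X)=0$, and $H^2(X,\C)\to H^2(X,\sO_X)\cong\C$ is onto. By cohomology and base change, $R^2f_*\sO_\sX$ is invertible and commutes with base change, and
\begin{equation}\label{eq K}
\mathcal K=\ker\bigl(H^2(X,\C)\otimes\sO_S\to R^2f_*\sO_\sX\bigr)
\end{equation}
is a subbundle. A section of $\mathcal K$ is represented by a \v Cech $2$-cocycle with values in $\sO_S$ which is the coboundary of a cochain $(f_{ab})$ of holomorphic functions on $\sX$.

Now let $\pi:Y\to X$ be a terminalization. By \cite[11.4]{KM92} it extends to a morphism $\sY\to\sX$ over $\Def^\lt(Y)$ with $\sX$ flat. We denote its fibers by $\pi_t:Y_t\to X_t$. They are bimeromorphic and satisfy $R\pi_{t*}\sO_{Y_t}=\sO_{X_t}$. Let
\[
r_t:H^{1,1}(Y,\R)\longrightarrow H^{1,1}(Y_t,\R)
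\]
be the projection along the \emph{fixed} plane $\langle\Re\sigma,\Im\sigma\rangle$. It is an isomorphism for small $t$. It changes a class only by an element of $H^2(X,\R)=H^2(\sX,\R)$.

The following refines \cite[Proposition 5]{Nam01}.

\begin{lemma}\label{lem kahler}
Let $\omega$ be a K\"ahler class on $X$. For small $t$ there are K\"ahler forms $\vartheta_t$ on $X_t$ of class $r_t\omega$ which, locally on $\sX$, are restrictions of a smooth family of K\"ahler forms on an ambient manifold. In particular $\pi_t$ is a terminalization.
\end{lemma}

\begin{proof}
The classes $r_t\omega$ form a smooth real section of $\mathcal K$. So on a finite cover $(\sU_a)$ they are represented by real cocycles which are coboundaries of functions $f_{ab}$, each a combination of holomorphic functions with coefficients smooth in $t$. The functions $\Im f_{ab}$ form a fiberwise pluriharmonic cocycle.

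Since $H^1(X,\sO_X)=0$, a pluriharmonic cocycle on $X$ is determined up to coboundaries by its class in $H^2(X,\R)$. Thus, with the appropriate normalization, $\Im f_{ab}=\varphi_a-\varphi_b$ on $X$ for smooth strictly plurisubharmonic functions $\varphi_a$. Extend these to ambient strictly plurisubharmonic functions.

Choose cutoff functions $0\leq\chi_b\leq1$ supported in $\sU_b$ such that the sets $\{\chi_b=1\}$ cover a neighborhood of $X$. For a small $\eps>0$, let $\psi_a$ be the regularized maximum, with parameter $\eps/10$, of the functions
\[
\varphi_b+\Im f_{ab}+\eps\chi_b.
\]
For small $t$ these differ from $\varphi_a+\eps\chi_b$ by less than $\eps/10$, so the index $b$ does not contribute where $\chi_b=0$. Hence $\psi_a$ is smooth and fiberwise strictly plurisubharmonic, and $\psi_a-\psi_b=\Im f_{ab}$. Put $\vartheta_t=dd^c\psi_a|_{X_t}$.
\end{proof}

For projective $X$ the next statement is due to Namikawa \cite{Nam06}. For smooth $Y$ and $b_2(X)>4$ it is proved in \cite[\S5]{BL21} using dense monodromy orbits. We use instead a vector field obtained by Hamiltonian regluing, as in Kaledin's twistor deformations; compare \cite{Nam08}.

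\begin{proposition}\label{prop flat}
Let $\sX'$ be a flat family of primitive symplectic varieties over a disc, with central fiber $X$. Let $Y\to X$ be a terminalization and $V$ a neighborhood of $0$ in $\Def^\lt(Y)$. Then for all small $s$ there is $t\in V$ with $X'_s\cong X_t$.
\end{proposition}

\begin{proof}
Put $b=b_2(Y)$. Since $H^0(X,T_X)=0$, the Kuranishi family of $X$ is universal, at $0$ and at all nearby points. Its relative bivector fields, that is, homomorphisms $\Omega^2\to\sO$, are represented by a linear space over $\Def(X)$ \cite{Fle81}. The fiber over $0$ is the line spanned by $\sigma^{-1}$. Imposing the Jacobi identity, we obtain a closed subgerm
\[
(S,0)\subset(\Def(X)\times\C,(0,1))
\]
which carries the universal Poisson deformation of $X$.

Extend a K\"ahler class of $X$ to a section of the bundle \eqref{eq K} on $S$, and let $(f_{ab})$ be the associated cochain. Its coboundary has values in $\sO_S$, so the Hamiltonian fields $\{f_{ab},\cdot\}$ form a cocycle. Regluing by $1+\epsilon\{f_{ab},\cdot\}$ gives a Poisson family over $S\times\operatorname{Spec}\C[\epsilon]/(\epsilon^2)$, and hence a vector field $\xi$ on $S$.

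Regluing preserves local triviality, so $\xi$ is tangent to the preimage of $\Def^\lt(X)$. The image of $\xi(0)$ in $H^1(X,T_X)\cong H^{1,1}(X)$ is a nonzero multiple of the K\"ahler class. Therefore $S$ is the product of a germ with a disc, with $\xi$ tangent to the disc \cite[2.12]{Fis76}, and the disc through $0$ maps nonconstantly to $\Def^\lt(X)$.

This disc contains a point with projective fiber. By Lemma \ref{lem transport} that fiber has a terminalization with second Betti number $b$. By Theorem \ref{thm proj}(1) the embedding dimension of $S$ at that point is at most $b-1$. By the product structure the same holds at $0$.

Let $T$ be the smooth germ of dimension $b-1$ of locally trivial deformations of $(Y,\sigma)$. Poisson brackets descend along $\sY\to\sX$, which gives a map $T\to S$. On the fiber over $0$ the class $[\sigma]\in H^2(Y,\C)$ is constant, so this fiber is a point by Theorem \ref{thm basic}(2). Thus $T\to S\subset(\C^{b-1},0)$ is finite and hence open.

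Finally, the fibers of $\sX'$ have one-dimensional spaces of bivector fields, so these spaces form a line bundle on the disc. A section extending $\sigma^{-1}$ is Poisson, and it lifts the classifying map of $\sX'$ to $S$.
\end{proof}

\begin{corollary}\label{cor class}
Two primitive symplectic varieties are flat deformation equivalent if and only if their terminalizations are locally trivially deformation equivalent.
\end{corollary}

\begin{proof}
Necessity follows from Propositions \ref{prop fan}(1) and \ref{prop flat}. For very general $t$ the variety $Y_t$ has no nonzero rational $(1,1)$-class, so $Y_t\cong X_t$. Hence $X$ and $Y$ are flat deformation equivalent, which gives sufficiency.
\end{proof}

\section{The period map and its strata}\label{sec period}

From now on we fix $\gF$ satisfying \eqref{star}. By Proposition \ref{prop fan}(1), the periods of a pair $(X,\omega)$ form one $\Gamma$-orbit. We say that $(Y,\mu)\in\gN$ \emph{realizes} $x=(p,\omega)\in\sC$ if it has period $p$ and $\mu^{-1}\omega$ is nef. In that case Theorem \ref{thm bpf} provides a contraction $\pi:Y\to X$ and a K\"ahler class on $X$ with period $x$. We must show that every point is realized, and that $X$ depends only on $x$.

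\subsection{Injectivity}
The realizing variety $Y$ is in general not unique, but its contraction is.

\begin{proposition}\label{prop unique}
Suppose $(Y,\mu)$ and $(Y',\mu')$ realize $x$, with contractions $\pi:Y\to X$ and $\pi':Y'\to X'$. Then there is an isomorphism $f:X\to X'$ with $\mu\pi^*f^*=\mu'\pi'^*$.
\end{proposition}

\begin{proof}
For $\alpha\in\Lambda_\R$ write $\alpha_Y=\mu^{-1}\alpha$ and $\alpha_{Y'}=\mu'^{-1}\alpha$. By Theorem \ref{thm T} the two marked varieties have isomorphic arbitrarily small deformations. As in \cite[Theorem 4.3]{Huy99} and \cite[\S6]{BL22}, the graphs subconverge to an effective cycle $G=G_0+\sum G_k$ in $Y\times Y'$. Here $G_0$ is the graph of a bimeromorphic map, and the other components dominate neither factor. Being a limit of graphs of marked isomorphisms, $G$ satisfies $\mathrm{pr}_{1*}(\mathrm{pr}_2^*\alpha_{Y'}\cap[G])=\alpha_Y\cap[Y]$.

Let $V$ be a K\"ahler resolution of $G_0$, with projections $a$ to $Y$ and $a'$ to $Y'$. In $H_{d-2}(Y,\R)$ we obtain
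\begin{equation}\label{eq cycle}
a_*\bigl((a^*\alpha_Y-a'^*\alpha_{Y'})\cap[V]\bigr)=\sum_k(\alpha_{Y'}\cdot C_k)[D_k].
\end{equation}
The sum runs over those $G_k$ whose image in $Y$ is a prime divisor $D_k$, and the effective curve $C_k\subset Y'$ is the general fiber of $G_k\to D_k$.

The kernel of $a_*$ on $H_{d-2}(V,\R)$ is spanned by exceptional divisors, by the localization sequence in Borel--Moore homology. Since $\omega_{Y'}$ is nef, \eqref{eq cycle} shows that $a^*\omega_Y-a'^*\omega_{Y'}$ is the class of a real divisor $E$ with $a_*E\geq0$. As $-E$ is $a$-nef, the negativity lemma gives $E\geq0$. By symmetry, the opposite class is also effective. Since $V$ is K\"ahler, $E=0$.

Thus $\pi a$ and $\pi'a'$ contract the same curves. Their fibers are connected by chains of curves, so there is an isomorphism $f$ with $f\pi a=\pi'a'$. Moreover $a_*E=0$ gives $\omega_{Y'}\cdot C_k=0$, so $\pi'$ contracts every $C_k$. If $\alpha_{Y'}=\pi'^*\beta$, then \eqref{eq cycle} now reads $(\alpha_Y-\pi^*f^*\beta)\cap[Y]=0$. By the Fujiki relation, $\alpha_Y=\pi^*f^*\beta$.
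\end{proof}

A realized point $x$ therefore determines a variety $X_x$, an embedding $\nu_x=\mu\pi^*$ of $H^2(X_x,\Z)$ into $\Lambda$, and a subspace $N(x)=\mu N(Y/X_x)\subset x^\perp$. The class $\omega$ is K\"ahler on $Y$ exactly when $N(x)=0$. We define $\Delta$ as the set of primitive $\delta\in\Lambda$ such that $N(x)=\Q\delta$ for some realized $x$. Proposition \ref{prop walls} will show that this notation agrees with Theorem \ref{thm flat}(2).

\subsection{Surjectivity}
We first describe a neighborhood of a realized point. Local deformation spaces are viewed as open subsets of $\Omega$.

\begin{proposition}\label{prop local}
Let $x=(p,\omega)$ be realized, and put $X=X_x$ and $N=N(x)$. There are finitely many $(Y_j,\mu_j)$ realizing $x$, a finite set $A\subset N\setminus\{0\}$, and a neighborhood $U$ of $x$ such that every $x'=(t,\omega')\in U$ has the following properties.
\begin{enumerate}
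\item On some $Y_{j,t}$ the class $\omega'$ contains a smooth form $\theta_{x'}\geq\frac12\pi_t^*\vartheta_t$, where $\vartheta_t$ is given by Lemma \ref{lem kahler} for $Y_j\to X$. If $x'\to x$ with $j$ fixed, then $\theta_{x'}\to\pi^*\vartheta_0$ smoothly.
\item This $Y_{j,t}$ realizes $x'$, and $N(x')\subset N$.
\item If $\omega'$ is orthogonal to no element of $A$, then $N(x')=0$.
\item If $x'\perp N$, then $N(x')=N$, and $(X_{x'},\nu_{x'})$ is the small locally trivial deformation of $(X,\nu_x)$ with period $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $Y_j$ and $\tau_j$ from Proposition \ref{prop fan}(3), with the induced markings. Let $A$ consist of normal vectors to the facets of the $\tau_j$. Let $V_j$ consist of rational generators of $\tau_j$, a basis of $H^{1,1}(X,\R)$, and the negatives of this basis. The cones spanned by the $V_j$ cover $p^\perp\cap\Lambda_\R$. For small $\eps>0$, each class $\omega+\eps v$ with $v\in V_j$ is the pullback of a K\"ahler class from a contraction of $Y_j$, by Proposition \ref{prop fan}(2).

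If $x'$ is close to $x$, then $\omega'=r_t\alpha$ with $\alpha$ close to $\omega$. For some $j$ we can write
\[
\alpha=\Bigl(1-\sum_{v\in V_j}c_v\Bigr)\omega+\sum_{v\in V_j}c_v(\omega+\eps v),\qquad 0\leq c_v\leq C|\alpha-\omega|.
\]
Apply Lemma \ref{lem kahler} to each of the finitely many classes on the right, and take the same combination of the pulled back forms. This proves (1) and shows that $\omega'$ is nef. A curve on which $\omega'$ vanishes is contracted by $\pi_t$, so it pairs to zero with $H^2(\sX,\Q)=H^2(X,\Q)$. This proves (2).

The classes $\alpha$ and $\omega'$ have the same component in $N_\R$. In case (3) it lies in the interior of $\tau_j$. Then all $(1,1)$-classes near $\omega'$ are nef on the same $Y_{j,t}$, so $\omega'$ is K\"ahler.

In case (4), Lemma \ref{lem transport} and Theorem \ref{thm basic}(2) show that $Y_{j,t}$ is a terminalization of the locally trivial deformation of $X$ with period $t$. The contracted curves are those with duals in $N$. By (2), and since $\omega'\perp N$, these are exactly the curves on which $\omega'$ vanishes.
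\end{proof}

For a negative vector or negative definite subspace $e$ of $\Lambda_\R$, put $\sC_e=\{x\in\sC\mid x\perp e\}$. This is a connected manifold, homogeneous under $\mathrm{SO}(e^\perp)^\circ\times\R_{>0}$. We write $C_p$ for the fiber of $\sC$ over $p\in\Omega$.

\begin{proposition}\label{prop walls}
The family $(\sC_\delta)_{\delta\in\Delta}$ is locally finite. Every $x\in\sC$ is realized, and $N(x)$ is spanned by $\Delta\cap x^\perp$.
\end{proposition}

\begin{proof}
\emph{Step 1.} For a negative vector $e\in\Lambda_\R$, let $G_e\subset\sC_e$ be the set of $(p,\omega)$ with $\Lambda\cap p^\perp\subset\R e$. It is the complement of countably many submanifolds of codimension at least two, so it is dense and connected.

Every point of $G_e$ is realized. Indeed, Theorem \ref{thm T} gives $(Y,\mu)$ with period $p$. By Theorem \ref{thm bpf}, a boundary point of its K\"ahler cone inside $C_p$ vanishes on a curve, so it lies in $e^\perp$. The K\"ahler cone thus contains a component of $C_p\setminus e^\perp$, and its closure contains $C_p\cap e^\perp$.

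\emph{Step 2.} Let $x$ be realized. By Proposition \ref{prop fan}(2), $N(x)$ is spanned by some elements of $\Delta\cap x^\perp$. Conversely, let $\delta\in\Delta\cap x^\perp$. On $G_\delta$ the function $N$ takes only the values $0$ and $\Q\delta$, and it is locally constant by Proposition \ref{prop local}(4). By the definition of $\Delta$ and the same statement, the value $\Q\delta$ occurs. So $N=\Q\delta$ on all of $G_\delta$. As $x$ is in the closure of $G_\delta$, Proposition \ref{prop local}(2) gives $\delta\in N(x)$.

\emph{Step 3.} Let $U$ and $A$ be as in Proposition \ref{prop local}, and suppose $\sC_\delta$ meets $U$ for some $\delta\in\Delta$. The classes $\omega'$ with $(t,\omega')\in U\cap\sC_\delta$ fill an open subset of $\delta^\perp$. By Step 2 and Proposition \ref{prop local}(3) they lie in $\bigcup_{a\in A}a^\perp$. So $\delta$ is proportional to an element of $A$, and the family is locally finite at realized points.

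Suppose that infinitely many distinct $\sC_{\delta_i}$ accumulate at some $x\in\sC$. Since $x^\perp$ is negative definite, the vectors $\delta_i/|q(\delta_i)|^{1/2}$ subconverge to a vector $e$ with $q(e)=-1$. The $\sC_{\delta_i}$ then accumulate at every point of $\sC_e$. This is impossible, because $\sC_e$ contains realized points by Step 1.

\emph{Step 4.} Fix $p\in\Omega$. The set of realized points of $C_p$ is nonempty by Theorem \ref{thm T} and open by Proposition \ref{prop local}. The hyperplanes $\delta^\perp$ with $\delta\in\Delta\cap p^\perp$ cut $C_p$ into a locally finite family of chambers. By Step 2, the K\"ahler cone of any $(Y,\mu)$ over $p$ avoids these hyperplanes and has its boundary in them, so it is a chamber. The realized set is therefore a locally finite union of closed chambers. It is closed, and hence equals $C_p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm flat}}
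Parts (1) and (2) follow from Corollary \ref{cor class} and Propositions \ref{prop unique} and \ref{prop walls}.

For (3), let $N$ be negative definite and spanned by a subset of $\Delta$. The stratum $\sC_N^\circ=\{x\mid N(x)=N\}$ is obtained from $\sC_N$ by removing a locally finite union of submanifolds of codimension three. It is nonempty and connected. By Proposition \ref{prop local}(4), the image $\Lambda_N$ of $\nu_x$ is constant on it, and
\[
\Phi:x\longmapsto(X_x,\nu_x)
\]
is a continuous open map to the $\Lambda_N$-marked locally trivial moduli space. Its nonempty fibers are the K\"ahler cones.

The image of $\Phi$ is also closed. If $(X,\nu)$ lies in its closure, some fiber over the ball of Lemma \ref{lem transport} lies in the image. Transporting its marked terminalization back to $X$ shows that $(X,\nu)$ lies in the image too. So the image is a connected component $\gN_N^\lt$, and $\sC_N^\circ$ parametrizes all the pairs in one locally trivial class. Together with (1) this proves the first assertion of (3).

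By Proposition \ref{prop flat}, the small flat deformations of $X=X_x$ are the varieties $X_t$. By Lemma \ref{lem kahler} they have periods $x'=(t,r_t\omega)$, and $N(x')\subset N(x)$ by Proposition \ref{prop local}. Conversely, let $N'\subset N(x)$ be spanned by a subset of $\Delta$. Since $r_t\omega\perp N(x)$, a very general $t\perp N'$ gives $N(x')=N'$. \qed

\subsection{Monodromy and locally trivial moduli}
We record what Theorem \ref{thm flat} says about a single stratum.

\begin{lemma}\label{lem index}
The group $\Gamma$ has finite index in $\O(\Lambda)$.
\end{lemma}

\begin{proof}
This is trivial in rank $3$ and is part of \cite[Theorem 1.1]{BL22} in rank at least $5$. In rank $4$ we use the same boundedness argument. Choose $x=(p,h)\in\sC$ with $\Lambda\cap p^\perp=\Z h$. The points of $\O(\Lambda)x\cap\sC$ are periods of polarized $\Q$-factorial terminal varieties of the same degree, with isomorphic polarized Hodge structures. These varieties form a bounded family \cite{Kol93}.

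Consider a component of the Zariski closure of their Hilbert points. On a dense open subset its period map is algebraic by Borel's theorem. It is constant on a Zariski dense set, and so is constant. By Theorems \ref{thm proj}(1) and \ref{thm basic}(2), the general fibers over the component are isomorphic as polarized varieties. Noetherian induction leaves finitely many isomorphism classes. Thus $\O(\Lambda)x\cap\sC$ consists of finitely many $\Gamma$-orbits. The stabilizer of $x$ is finite, so the claim follows.
\end{proof}

\begin{corollary}\label{cor lt}
Let $X=X_x\in\gF$ and $N=N(x)$.
\begin{enumerate}
\item The period map $\gN_N^\lt\to\Omega\cap N^\perp$ is surjective, and bijective over very general points. The points of a fiber are pairwise inseparable, and their underlying varieties are bimeromorphic.
\item Taking K\"ahler cones is a bijection from the fiber over $p$ to the set of chambers into which the hyperplanes $\delta^\perp$, with $\delta\in(\Delta\cap p^\perp)\setminus N$, cut $C_p\cap N^\perp$.
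\item The locally trivial monodromy group of $X$ is the image of the stabilizer of $N$ in $\Gamma$. It has finite index in $\O(\Lambda_N)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The fiber of $\sC_N^\circ$ over $p$ is the disjoint union of the open convex fibers of $\Phi$, which gives (2). For very general $p$ there is only one chamber, so any two points in a fiber have a common deformation arbitrarily close to both. Their terminalizations are inseparable in $\gN$ and hence bimeromorphic. This gives (1).

The map $\Phi$ is equivariant for the stabilizer of $N$, so this group preserves $\gN_N^\lt$. Conversely, suppose $g\in\O(\Lambda_N)$ preserves $\gN_N^\lt$. For $y\in\sC_N^\circ$, the points $y$ and $gy$ are periods of the same pair. So $gy=\gamma y$ for some $\gamma\in\Gamma$, and then $\gamma N=N$. If $y$ is very general, this forces $\gamma|_{N^\perp}=g$. Finally, a congruence subgroup of $\O(\Lambda_N)$ extends to $\Lambda$ by the identity on $N$, so the index is finite by Lemma \ref{lem index}.
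\end{proof}

\begin{remark}
In \cite[\S5]{BL21} the monodromy group is described through the stabilizer of one resolution chamber. For small contractions the group in (3) can be larger, because a flop does not change $X$. For example, let $S$ be a $K3$ surface with a $(-2)$-curve $c$, and let $2e$ be the exceptional class on $S^{[2]}$. The plane $c^{[2]}$ corresponds to $\delta=2c-e$. The product of the reflections in $c$ and $e$ sends $\delta$ to $-\delta$, while the reflection in $\delta$ is not integral.
\end{remark}

\section{Ricci-flat metrics in flat families}\label{sec metric}

A K\"ahler class on $X$ contains a unique positive current with bounded potentials whose Monge--Amp\`ere measure is a multiple of $(\sigma\bar\sigma)^n$ \cite{EGZ09,Pau08}. We denote it again by $\omega$. On $X^\reg$ it is a smooth Ricci-flat K\"ahler metric $g$.

Let $(\tilde X,\tilde\omega)$ be a K\"ahler log resolution which is an isomorphism over $X^\reg$. Let $E$ be its exceptional divisor and put $\ell=-\log|s_E|^2\geq1$. The Laplacian estimate in these references, together with the equation, gives $e^{-C\ell}\tilde\omega\leq\omega\leq e^{C\ell}\tilde\omega$.

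\begin{theorem}[{\cite[Corollary 1.2]{GSS26}}]\label{thm rcd}
The metric completion of $(X^\reg,g)$, with the volume measure, is a compact non-collapsed $\mathrm{RCD}(0,d)$ space. It is canonically homeomorphic to $X$.
\end{theorem}

We use the standard analysis on such spaces: the Bishop--Gromov, Poincar\'e, Sobolev and mean value inequalities, heat kernel bounds, and the Sobolev-to-Lipschitz property. Functions with bounded Laplacian are locally Lipschitz, and functions with Laplacian in $L^2$ have Hessian locally in $L^2$ \cite{Gig18}. For compactness, convergence of volume and tangent cones we refer to \cite{DG18}. The Laplacian is written $\triangle$.

\begin{lemma}\label{lem forms}
\begin{enumerate}
\item There are cutoff functions $\eta_T\in C_c^\infty(X^\reg)$ increasing to $1$ with $\int\ell^2|d\eta_T|^2\to0$.
\item Let $U\subset X$ be open and let $\lambda$ be a holomorphic form on $U^\reg$. Then, locally on $U$, $|\lambda|$ is bounded and $\nabla\lambda\in L^2$.
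\end{enumerate}
\end{lemma}

\begin{proof}
The form $\Theta=dd^c\ell$ extends smoothly to $\tilde X$, and $\int_{X^\reg}\Theta\wedge\omega^{m-1}=0$ because $E$ is exceptional. By Stokes' theorem,
\[
\int_{\{\ell=T\}}d^c\ell\wedge\omega^{m-1}=-\int_{\{\ell>T\}}\Theta\wedge\omega^{m-1}.
\]
Integrating in $T$ gives $\int|d\ell|^2\leq C\int\ell\,\tilde\omega\wedge\omega^{m-1}$, which is finite by the Chern--Levine--Nirenberg inequality. So $\eta_T=\chi(\ell/T)$ satisfies (1) for any fixed cutoff function $\chi$.

Since $g$ is Ricci-flat, $w=\log(1+|\lambda|^2)$ is subharmonic on $U^\reg$. The form $\lambda$ extends to the resolution \cite{KS21}, so locally $w\leq C\ell$. Caccioppoli's inequality with the cutoffs of (1) shows that $w\in W^{1,2}_{\mathrm{loc}}(U)$, and then $w$ is weakly subharmonic on $U$. Hence it is locally bounded. Testing $\triangle|\lambda|^2=2|\nabla\lambda|^2$ against the same cutoffs gives $\nabla\lambda\in L^2_{\mathrm{loc}}$.
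\end{proof}

By (1) and truncation, compactly supported sections of a Hermitian bundle on $X^\reg$ are dense in $W^{1,2}$. This justifies the integrations by parts below, and shows that bounded subharmonic functions on $X^\reg$ are constant. By (2), applied to differentials of holomorphic functions, smooth functions on $X$ are Lipschitz with bounded Laplacian and Hessian in $L^2$.

It also follows that $\sigma$ is parallel. Write $\Re\sigma=g(J\cdot,\cdot)$. The eigenbundles of $J^2$ split $\sigma$ into holomorphic $2$-forms, so $J^2$ is a scalar. If $q(\Re\sigma)=q(\omega)$, the Fujiki relation gives $J^2=-1$. Thus $g$ is hyperk\"ahler.

The proof of the next proposition follows the usual pattern for non-collapsed degenerations of Calabi--Yau metrics; compare \cite{RZ11,OO21}.

\begin{proposition}\label{prop cont}
If $x_i=(t_i,\omega_i)\to x=(p,\omega)$ in $\sC$, then $(X_{x_i},\omega_i)\to(X_x,\omega)$.
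\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence. We may thus assume that the index $j$ of Proposition \ref{prop local} is constant. Put $Y=Y_j$, $X=X_x$, $X_i=X_{x_i}$ and $\theta_i=\theta_{x_i}$. We have contractions $Y_{t_i}\to X_i\to X_{t_i}$. Let $\vartheta_i$ be the pullback of $\vartheta_{t_i}$.

The locally trivial family $\sY$ has a simultaneous resolution \cite[\S2]{BGL22}. On its fibers write $\omega_i=\theta_i+dd^cu_i$ with $\sup u_i=0$. The forms $\theta_i$ are semipositive and uniformly bounded, their volumes are bounded below, and the Monge--Amp\`ere densities are uniformly bounded. The uniform estimate for this situation \cite[Theorem A]{DGG23} gives $|u_i|\leq C$.

The ambient metrics of Lemma \ref{lem kahler} have uniformly bounded curvature. The Chern--Lu inequality and $\theta_i\geq\frac12\vartheta_i$ therefore give, on $X_i^\reg$ and for a uniform constant $A$,
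\[
\triangle H\geq\tr_{\omega_i}\vartheta_i-C,\qquad H=\log\tr_{\omega_i}\vartheta_i-Au_i.
\]
So $\triangle H>0$ wherever $H$ exceeds a uniform constant $C'$. The function $\max(H-C',0)$ is subharmonic, and it is bounded by Lemma \ref{lem forms}. It is therefore constant, and so zero. This proves $\vartheta_i\leq C\omega_i$.

Identify compact subsets of $X^\reg$ with subsets of the $X_{t_i}$ by a smooth trivialization. The contractions are isomorphisms over these sets. There the last inequality and the Monge--Amp\`ere equation bound $\omega_i$ from both sides, and the Evans--Krylov and Schauder estimates give smooth subconvergence. The limit has a bounded potential, so by uniqueness it is the Ricci-flat metric of $(X,\omega)$.

Each $X_i$ has bounded volume and contains a unit ball of definite volume. By Bishop--Gromov the diameters are bounded, so a subsequence converges to a compact non-collapsed $\mathrm{RCD}(0,d)$ space $Z$. Smooth convergence gives a local isometry $\iota:X^\reg\to Z$. The maps $X_i\to\sX$ are uniformly Lipschitz, so they subconverge to a continuous map $\Pi:Z\to X$ with $\Pi\iota=\mathrm{id}$. Hence $\iota$ is injective. By convergence of volume its image has full measure, and so is dense.

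By Theorem \ref{thm rcd}, $\iota$ extends to a $1$-Lipschitz surjection $X\to Z$. It is a homeomorphism since $\Pi\iota=\mathrm{id}$. For $y\in X$, the cutoffs $\eta_T$ show that $d_X(y,\iota^{-1}(\cdot))$ lies in $W^{1,2}(Z)$ with gradient at most $1$. It is thus $1$-Lipschitz on $Z$, and $\iota$ is an isometry.
\end{proof}

\begin{lemma}\label{lem limit}
If a sequence of pairs converges to both $(X,\omega)$ and $(X',\omega')$, these two pairs are isomorphic.
\end{lemma}

\begin{proof}
Composing the approximations and passing to a subsequence, we get an isometry $f:X\to X'$. It is holomorphic on $X^\reg\cap f^{-1}(X'^\reg)$, which has full measure. If $h$ is a local holomorphic function on $X'$, then $h\circ f$ is Lipschitz and $\bar\partial(h\circ f)=0$ almost everywhere. So $f$ is holomorphic on $X^\reg$, and on $X$ by normality. The same holds for $f^{-1}$. Finally $f$ identifies the two currents, and hence their classes.
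\end{proof}

\section{Collapsing and divergence of periods}\label{sec collapse}

A point $x\in\sC$ spans a positive $3$-plane in $\Lambda_\R$. Write $v=v^++v^-$ for the decomposition along this plane and its orthogonal complement, and put $\|v\|_x^2=q(v^+)-q(v^-)$. The main step towards Theorem \ref{thm metric} is the following.

\begin{theorem}\label{thm gap}
For each $D$ there is $c>0$ with the following property. Let $(Y,\mu)\in\gN$, and let $\omega$ be a K\"ahler class with $q(\omega)=1$ whose Ricci-flat metric has diameter at most $D$. Then the period $x$ satisfies $\|v\|_x\geq c$ for all nonzero $v\in\Lambda$.
\end{theorem}

A short class gives a line bundle with small curvature, whose degree bounds the first eigenvalue from below. We contradict this bound by finding an almost parallel section of a power of the bundle and improving it by iteration. All the metrics in question have the same volume, and we normalize their measures to have mass one. Unmarked norms of tensors are $L^2$ norms.

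\subsection{Connections with small curvature}
Let $L$ be a smooth Hermitian line bundle on $Y$. A smooth unitary connection on $L|_{Y^\reg}$ is \emph{admissible} if, in smooth unit frames on open subsets of $Y$, it has the form $d+\ii\gamma$ with $\gamma$ locally in $L^\infty\cap W^{1,2}$. We write $F=d\gamma$ for its curvature.

\begin{lemma}\label{lem connection}
Let $v\in\Lambda$ be nonzero and isotropic. There are an admissible connection and a parallel $2$-form $\kappa$ of pointwise norm one such that $\langle F,\kappa\rangle$ is a constant $\tau>0$ with
\[
\|F\|\leq C_0\tau,\qquad \tau\leq C_0\|v\|_x.
\]
The constant $C_0$ depends only on $\gF$.
\end{lemma}

\begin{proof}
Normalize $\sigma$ by $q(\Re\sigma)=1$. Write $2\pi v=[\theta]+\Re(z\sigma)$, where $z\in\C$ and $\theta$ is locally $dd^c\rho_a$ with $\rho_a$ smooth. As $\tr_\omega\theta$ is bounded, there is a Lipschitz function $u$ with Hessian in $L^2$ such that $\theta'=\theta+dd^cu$ has constant trace. Put $F=\theta'+\Re(z\sigma)$.

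Let $U_a\subset Y$ be a small contractible Stein open set, with preimage $\tilde U_a$ in a resolution. There $\sigma$ is exact, since its class comes from $Y$. As $H^1(\tilde U_a,\sO)=0$, it has a holomorphic primitive $\lambda_a$. By Lemma \ref{lem forms}, the primitives $\gamma_a=d^c(\rho_a+u)+\Re(z\lambda_a)$ of $F$ are locally in $L^\infty\cap W^{1,2}$.

By rationality of the singularities, $H^1(\tilde U,\C)=0$ for every contractible $U$. So, after refining the cover, $\gamma_a-\gamma_b=dh_{ab}$ with $h_{ab}$ pluriharmonic. The coboundary of $(h_{ab})$ represents $\pm2\pi v$. After adding constants to the $h_{ab}$, the functions $e^{\ii h_{ab}}$ therefore define a Hermitian line bundle on $Y$ with an admissible connection of curvature $F$.

By Stokes' theorem, $\int\theta'^k\wedge\omega^{m-k}$ is the cohomological intersection number for $k=1,2$. The pointwise Hodge--Riemann identity expresses $\|\theta'\|^2$ through these two numbers, so the Fujiki relation gives $\|F\|\leq C\|v\|_x$. The pointwise projection of $F$ to the span of $\omega,\Re\sigma,\Im\sigma$ is the parallel form of class $2\pi v^+$. Let $\kappa$ be its normalization. Then $\tau$ is a fixed multiple of $q(v^+)^{1/2}=\|v\|_x/\sqrt2$.
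\end{proof}

Call $B(y,r)$ \emph{$\eps$-flat} if every ball $B(z,\rho)$ with $d(y,z)+\rho\leq r$ has Riemannian volume at least $1-\eps$ times the Euclidean one. We do not need to know whether such balls contain singular points. The next proof adapts Simon's scaling argument \cite{Sim97}.

\begin{lemma}\label{lem gauge}
There are $\eps,c,C>0$ depending only on $n$ with the following property. For every $\eps$-flat ball $B(y,r)$ and every admissible connection, there is a unit section $e\in W^{1,2}$ over $B(y,cr)$ with $\|\nabla e\|\leq Cr\|F\|_{L^2(B(y,r))}$.
\end{lemma}

\begin{proof}
By the Reifenberg theorem \cite{KM21}, a concentric ball of comparable radius lies in a contractible open set, where $L$ has a smooth unit frame. After shrinking and rescaling, we may assume that $r=1$ and that the connection is given on $B(y,1)$ by a form $\gamma\in W^{1,2}$. For a ball $B$ put
\[
Q(B)=\inf_h\|\gamma-dh\|_{L^2(B)},\qquad M=\sup_{d(y,z)+10\rho\leq1}\rho\,Q(B(z,\rho))<\infty.
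\]
It suffices to prove $M\leq C\|d\gamma\|$.

Otherwise there is a sequence of examples with $\eps\to0$ and $\|d\gamma\|/M\to0$. In each, choose a ball that attains at least half of the supremum. Rescale it to a unit ball $B_1$, and multiply $\gamma$ by a constant so that $Q(B_1)=1$. Then the concentric balls $B_{10}$ converge to a Euclidean ball, $\|d\gamma\|_{L^2(B_{10})}\to0$, and $Q(B(z,\frac12))\leq4$ for all $z\in B_5$.

We first show that $Q(B_3)$ is bounded. Cover the closed Euclidean ball of radius $4$ by finitely many balls of radius $1/10$ with centers in it, and lift the centers to points $z_a$. Choose $h_a$ on $B(z_a,\frac12)$ with $\|\gamma-dh_a\|\leq5$. For adjacent indices, the Poincar\'e inequality on $B(z_a,\frac14)$ gives constants $c_{ab}$ such that $h_a-h_b-c_{ab}$ is bounded in $L^2$. The cochain $(c_{ab})$ then has bounded coboundary. The nerve of the cover is contractible, so $c_{ab}=c_a-c_b+O(1)$. Gluing the $h_a-c_a$ with a Lipschitz partition of unity gives the bound.

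Replace $\gamma$ by the minimizer $\gamma-dh$ on $B_3$. Then $d^*\gamma=0$, and $\gamma$ is still locally in $W^{1,2}$ because $\triangle h\in L^2$. By the Bochner identity, $\gamma$ is bounded in $W^{1,2}(B_2)$, and hence in $L^p(B_2)$ for some $p>2$.

Let $u=(u_1,\dots,u_d)$ be harmonic splitting maps converging to the Euclidean coordinates \cite{BNS22}. They have bounded gradients, and $\langle du_j,du_k\rangle\to\delta_{jk}$ and $\nabla^2u_j\to0$ in $L^2$. The functions $\gamma_j=\langle\gamma,du_j\rangle$ are bounded in $W^{1,1}\cap L^p$, so they subconverge strongly in $L^2$. Also $\gamma-\sum\gamma_jdu_j\to0$ in $L^2(B_2)$.

Pair $d\gamma$ with $\phi(u)\,du_j\wedge du_k$ for a test function $\phi$, and integrate by parts. The terms containing $\nabla^2u$ tend to zero, so the limit form $\sum\gamma_jdx_j$ is closed. Write it as $df$. Approximating $f$ in $W^{1,2}$ by smooth functions and composing them with $u$, we get $Q(B_1)\to0$. This is a contradiction.
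\end{proof}

The argument for the next lemma goes back to Cheeger, Colding and Tian \cite{CCT02}.

\begin{lemma}\label{lem codim}
Let $Z$ be a non-collapsed limit of the spaces in Theorem \ref{thm gap}. The points of $Z$ without a Euclidean tangent cone form a set of Hausdorff dimension at most $d-3$.
\end{lemma}

\begin{proof}
By the stratification theorem \cite{DG18}, it suffices to show that a tangent cone which splits off $\R^{d-2}$ is Euclidean. Such a cone is a limit of rescalings of our spaces. On balls approximating a ball about the vertex, there are harmonic functions $u_1,\dots,u_{d-2}$ and functions $b$ with $\triangle b=d$ which converge strongly in $W^{1,2}$ to the linear coordinates and to $r^2/2$ \cite{AH18}. On smaller balls they are uniformly Lipschitz, and the Bochner formula gives $\nabla^2u_j\to0$ and $\nabla^2b-g\to0$ in $L^2$.

A real subspace of codimension two generates a quaternionic vector space. By the Poincar\'e inequality, the inner products of the fields $\nabla u_j,I\nabla u_j,J\nabla u_j,K\nabla u_j$ subconverge to constants. Suitable constant combinations of them are therefore bounded fields $e_1,\dots,e_d$ with $\langle e_j,e_k\rangle\to\delta_{jk}$ and $\nabla e_j\to0$ in $L^2$.

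The functions $f_j=\langle\nabla b,e_j\rangle$ satisfy $\nabla f_j-e_j\to0$ in $L^2$. Since $\operatorname{div}e_j\to0$, so do their harmonic replacements. These form splitting maps to $\R^d$ with errors tending to zero, so the cone is Euclidean \cite{BNS22}.
\end{proof}

\subsection{Proof of Theorem \ref{thm gap}}
Suppose there are $(Y_i,\omega_i)$ as in the theorem and $v_i\neq0$ with $\|v_i\|_{x_i}\to0$. Since $|q(v_i)|\leq\|v_i\|_{x_i}^2$, we may assume that the $v_i$ are isotropic. We may also assume that the $Y_i$ converge to a space $Z$.

By Kato's inequality and the uniform heat kernel bound, any combination $a$ of eigensections of a connection Laplacian $\nabla^*\nabla$ with eigenvalues at most $1$ satisfies $\|a\|_\infty\leq C\|a\|$. In particular, on real $1$-forms the number of such eigenvalues is bounded. After passing to a subsequence, there are $\mu_0>0$ and spaces $P_i$ spanned by eigenforms such that the eigenvalues on $P_i$ tend to zero, while those on $P_i^\perp$ are at least $\mu_0$.

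Let $\kappa_i$ be the forms given by Lemma \ref{lem connection}. For $\tau>0$, say that a sequence of admissible connections on the $Y_i$ has \emph{type $\tau$} if
\[
\limsup\|F_i\|\leq C_0\tau\qquad\text{and}\qquad\|\langle F_i,\kappa_i\rangle-\tau\|\to0.
\]
Let $\lambda_i$ be the lowest eigenvalue of $\nabla^*\nabla$ on the $i$-th line bundle, and call $\lambda=\limsup\lambda_i$ the \emph{level} of the sequence. Let $s=s_i$ be a lowest eigensection with $\|s\|=1$. If $\lambda<1$, then $\|s\|_\infty\leq C$ for large $i$.

\smallskip
\emph{Step 1. A sequence of type $\tau$ and level $\lambda<1$ satisfies $\liminf\lambda_i\geq\tau$.}
Since $\kappa_i$ is parallel, integration by parts gives
\[
\Bigl|\int\langle F_i,\kappa_i\rangle|s|^2\Bigr|=\Bigl|\int\kappa_i^{jk}\langle\nabla_js,\nabla_ks\rangle\Bigr|\leq\|\nabla s\|^2=\lambda_i.
\]
The left side tends to $\tau$.

\smallskip
\emph{Step 2. There is $C_1>1$, independent of $\tau$, such that a sequence of type $\tau$ and level $\lambda<1$ can be replaced by one of type $\tau$ and level at most $C_1\lambda^2$.}
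In a local frame, $s$ is a bounded function with Laplacian in $L^2$. So $\nabla s\in W^{1,2}$. Integrating $\int\min(|\nabla s|,R)^2|\nabla s|^2$ by parts and letting $R\to\infty$ gives
\[
\|\nabla s\|_{L^4}^2\leq C\|s\|_\infty\|\nabla^2s\|.
\]
As the metric is Ricci-flat, commuting derivatives and integrating by parts gives
\[
\|\nabla^2s\|^2\leq\lambda_i^2+C\|F_i\|\bigl(\|\nabla s\|_{L^4}^2+\|s\|_\infty\|\nabla^2s\|\bigr).
\]
By Step 1 we have $\|F_i\|\leq2C_0\lambda_i$ for large $i$. Hence
\begin{equation}\label{eq hess}
\|\nabla^2s\|+\|\nabla s\|_{L^4}^2\leq C\lambda_i.
\end{equation}

Write $\langle\nabla s,s\rangle=\frac12d|s|^2+\ii\beta$ with $\beta$ real. By \eqref{eq hess}, both $\triangle|s|^2$ and $\nabla\beta$ have norm at most $C\lambda_i$. The Poincar\'e inequality then gives $\|1-|s|^2\|_{W^{1,2}}\leq C\lambda_i$. Since $s$ is bounded, also $\|1-|s|^2\|_{L^4}^2\leq C\lambda_i$.

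Let $a$ be the projection of $\beta$ to $P_i$. It is bounded, and it satisfies $\|\beta-a\|\leq C\mu_0^{-1/2}\lambda_i$ and $\|\nabla a\|\to0$. So the connections $\nabla-\ii a$ are admissible and again have type $\tau$. Because the bundle has rank one, $|s|^2\nabla s=\langle\nabla s,s\rangle s$. Therefore
\[
(\nabla-\ii a)s=(1-|s|^2)\nabla s+\bigl(\tfrac12d|s|^2+\ii(\beta-a)\bigr)s.
\]
By H\"older's inequality and the bounds above, the right side has norm at most $C\lambda_i$. This proves Step 2.

Iterating Step 2 from a level below $1/C_1$ would produce a level below $\tau$ after finitely many steps, against Step 1. So \emph{every sequence of positive type has level at least $1/C_1$}. The same holds along subsequences.

\smallskip
\emph{Step 3. Along a subsequence, there is a sequence of positive type and level less than $1/C_1$.}
We remove holonomy by taking a bounded power, as Donaldson and Sun do in \cite{DS14}.

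Let $\eps$ be as in Lemma \ref{lem gauge}. Consider the points of $Z$ that are centers of a ball whose approximations in $Y_i$ are $\eps$-flat for all large $i$. They form an open set. By convergence of volume and Bishop--Gromov, it contains every point with a Euclidean tangent cone. By Lemma \ref{lem codim}, its compact complement can be covered by finitely many balls $B(z_k,r_k)$ with $\sum r_k^{d-2}$ as small as we wish.

Lift the centers to $Y_i$, and take the minimum of the standard radial cutoffs which vanish on $B(z_k,2r_k)$. For large $i$ we obtain uniformly Lipschitz functions $0\leq\chi\leq1$ on $Y_i$ with
\[
\|\chi\|^2\geq\tfrac12,\qquad\|d\chi\|^2\leq\tfrac1{8C_1}.
\]
There are $r>0$ and a fixed number of balls $B_a=B(y_a,r)$ covering the support of $\chi$ such that the balls $B(y_a,4r/c)$ are $\eps$-flat. We may write $\chi=\sum\chi_a$, with $\chi_a$ uniformly Lipschitz and supported in $B_a$. From now on constants may depend on this cover, but not on $i$.

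Let $L$ be any line bundle on $Y_i$ with an admissible connection. Lemma \ref{lem gauge} gives unit sections $e_a$ over $B(y_a,4r)$ with $\|\nabla e_a\|\leq C\|F\|$. If $B_a$ meets $B_b$, the Poincar\'e inequality gives $c_{ab}\in\mathrm U(1)$ with $\|e_a-c_{ab}e_b\|_{L^2(B_b)}\leq C\|F\|$.

Let $\eta>0$. By the pigeonhole principle there is $l_0$, depending only on $\eta$ and the number of balls, such that $|c_{ab}^l-1|<\eta$ for all $a,b$ and some $1\leq l\leq l_0$. Consider the section $s=\sum\chi_ae_a^{\otimes l}$ of $L^l$. On $B_b$ we have
\[
s-\chi e_b^{\otimes l}=\sum_a\chi_a\bigl(e_a^{\otimes l}-e_b^{\otimes l}\bigr),
\]
and the right side has $W^{1,2}$ norm at most $C(\eta+l_0\|F\|)$. Choose first $\eta$ and then $\tau_0>0$ small. Whenever $\|F\|\leq2C_0\tau_0$, the Rayleigh quotient of $s$ is then at most $1/(2C_1)$.

Finally let $L_i$ and $\tau_i$ be given by Lemma \ref{lem connection} for $v_i$. Since $\tau_i\to0$, there are integers $k_i$ with $k_i\tau_i\to\tau_0$. Apply the construction to $L=L_i^{k_i}$, and pass to a subsequence on which $l$ is constant. The bundles $L_i^{lk_i}$ have type $l\tau_0$ and level at most $1/(2C_1)$. This contradicts the conclusion of Step 2. \qed

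\subsection{Proof of Theorem \ref{thm metric}}
By Proposition \ref{prop cont} the diameter is continuous on $\Gamma\backslash\sC$, so the set in (2) is closed. On it the volume, a constant multiple of $q(\omega)^n$, is bounded above by Bishop's inequality and below by hypothesis. After rescaling and enlarging $D$, we may restrict to $q(\omega)=1$.

Points with $N(x)=0$ are dense, and they are periods of K\"ahler classes on members of $\gN$. Theorem \ref{thm gap} and continuity therefore give $\|v\|_x\geq c$ for all nonzero $v\in\Lambda$ and all $x$ in our set. By Mahler's criterion for the orthogonal group \cite[\S8]{Bor69}, the set is relatively compact modulo $\O(\Lambda)$. By Lemma \ref{lem index} it is relatively compact modulo $\Gamma$. This proves (2).

One direction of (1) is Proposition \ref{prop cont}. Conversely, suppose $(X_i,\omega_i)\to(X,\omega)$. The diameters are bounded and the volumes are bounded below, so by (2) the periods stay in a compact set. By Proposition \ref{prop cont} and Lemma \ref{lem limit}, each of their accumulation points is the period of $(X,\omega)$. The last assertion of the theorem follows from (2) and Proposition \ref{prop cont}. \qed

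\end{document}
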